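\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\git}{/\!\!/}
\renewcommand{\labelenumi}{\normalfont(\roman{enumi})}

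\begin{document}
\title{From braids to integral points on character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1992, Simpson conjectured that rigid local systems are integral. Coccia and Litt recently proposed a generalisation: integral points should be potentially Zariski dense in every relative character variety of a Chevalley group. For curves this has been proven in rank one and, for quasi-unipotent boundary monodromy, for $\mathrm{SL}_r$.

We prove their conjecture for all curves and all split reductive groups, in the stronger form that integral representations are dense in the representation variety. The conjugacy classes at the punctures may moreover be prescribed exactly when the genus is at least two, or when the group is simple and enough of the classes are noncentral. The proof carries unipotent elements across a positive braid, as in the construction of generalised Steinberg slices. This reduces the problem to tori and to intersections of conjugacy classes with slices.
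\end{abstract}

\tableofcontents

\section{Introduction}

In 1992, Simpson conjectured that a rigid local system on a smooth complex projective variety comes from geometry, so that in particular its monodromy is defined over a ring of algebraic integers \cite{Sim}. Integrality was established for cohomologically rigid local systems by Esnault and Groechenig \cite{EG}, and their theorem was extended to reductive structure groups by Klevdal and Patrikis \cite{KP}.

In 2025, Coccia and Litt proposed a version for moduli spaces of any dimension \cite{CL}. Let $Y$ be a smooth connected complex variety with a projective simple normal crossings compactification whose boundary has $n$ components, and let $G$ be a Chevalley group. Monodromy around the boundary defines a morphism
\[
\mathrm{Hom}\bigl(\pi_1(Y),G\bigr)\git G\longrightarrow(G\git G)^n,
\]
whose fibres are the \emph{relative character varieties} of $Y$. They conjecture that the fibre over any $\Zb$-point has a Zariski dense set of points over the ring of integers $\OO_K$ of a single number field $K$. No primes may be inverted.

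They proved this in rank one, by reducing to curves and then finding an integral point with dense orbit under the mapping class group. Very recently, a preprint of OpenAI established it for $\mathrm{SL}_r$ on curves with quasi-unipotent boundary monodromy, allowing the conjugacy classes at the boundary to be prescribed exactly \cite{OAI}. We are not aware of such a result for the other Dynkin types, and the aim of this paper is to prove the conjecture on curves for every group.

One step of our method also appears in the theory of cross sections. Steinberg's slice \cite{St65} was generalised to other Weyl group elements by Sevostyanov \cite{Sev} and by He and Lusztig \cite{HL}, and these constructions were unified by Malten \cite{Mal}. Following He and Lusztig, Malten writes a chain of Bruhat cells as a product of affine spaces and carries unipotent elements across the resulting positive braid \cite[\S3.1]{Mal}. This involves no division, which is why his cross sections exist over any base. We apply the same step (Lemma \ref{lem:cross}) to a braid read off from the defining relation of a surface group. For $\mathrm{GL}_r$ such braids were introduced by Mellit, who used them to decompose character varieties with generic eigenvalues and to study their cohomology \cite{Mel}.

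\begin{notation}
Throughout, $G$ is a split connected reductive group over $\Z$ with Borel subgroup $B=TN$, opposite unipotent subgroup $N_-$ and Weyl group $W$. For a simple root $\alpha_i$ we let $e_i(z)$ and $\dot s_i$ be the images of $\left[\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right]$ and $\left[\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right]$ under the corresponding homomorphism $\mathrm{SL}_2\to G$, and we put $p_i(z):=e_i(z)\dot s_i$. Reduced words then furnish lifts $\dot w\in G(\Z)$ of all $w\in W$. A variety is identified with its set of complex points.
\end{notation}

The first ingredient is a form of Deodhar's decomposition \cite{Deo}. It says that the equation for a braid to close up is monomial in suitable integral coordinates.

\begin{lem*}
Let $w_1,\dots,w_k\in W$ and put $\mathbf T:=\dot w_1T\times\dots\times\dot w_kT$. There are finitely many pairs of morphisms over $\Z$
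\[
\nu:\mathbf T\times\Gm^a\times\A^b\longrightarrow N^k,\qquad\theta:\mathbf T\times\Gm^a\longrightarrow T,
\]
with $a$ and $b$ depending on the pair, such that for every $x\in\mathbf T(\C)$ we have
\[
\{u\in N^k:u_1x_1\cdots u_kx_k\in N\}=\bigcup_{(\nu,\theta)}\{\nu(x,\eta,z):\theta(x,\eta)=1\}.
\]
\end{lem*}

\begin{example}
In $\mathrm{SL}_2$ the product $p_1(z_1)p_1(z_2)p_1(z_3)$ lies in $B$ if and only if $z_2z_3=1$. This locus is $\Gm\times\A^1$, and on it the diagonal entries of the product are $-z_2^{-1}$ and $-z_2$.
\end{example}

The second ingredient is needed because, outside of type $\mathsf A$, a conjugacy class cannot always be described by a flag. We replace the class by its intersection with a slice.

\begin{defn}
For a conjugacy class $C$, let $w_C\in W$ be the element such that $C^\circ:=C\cap Bw_CB$ is open and dense in $C$, and put
\[
S_C:=C\cap\dot w_CB.
\]
\end{defn}

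If $w_C$ is the longest element $w_\circ$, then $S_C$ consists of the $T$-conjugates of the points in which $C$ meets the transverse slice $\dot w_\circ T^{w_\circ}N$ of \cite{Mal}.

\begin{defn}
Let $V$ be a variety over a number field $K$. The \emph{congruence topology} on $V(K)$ has as a basis the sets
\[
\{v'\in V(K):f_i(v')-f_i(v)\in\OO_K\text{ for all }i\},
\]
where $v\in V(K)$ and the $f_i$ are finitely many regular functions on $V$. We say that $V$ \emph{spreads} if it is geometrically irreducible and every nonempty congruence open subset of $V(K)$ is Zariski dense. We call $K$ \emph{large} if it is totally imaginary of degree at least four.
\end{defn}

Thus on a variety that spreads, one integral point yields a dense set of them.

\begin{prop*}
Let $C$ be a conjugacy class defined over a large number field. Then $S_C$ is smooth and spreads.
\end{prop*}

\begin{example}
For $c\in\mathrm{SL}_2$, a conjugate $y^{-1}cy$ lies in the big cell when the binary quadratic form $v\mapsto\det(v,cv)$ is nonzero on the first column of $y$. Here the proposition comes down to Pell's equation.
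\end{example}

\begin{defn}
A subset $Z\subseteq G(\C)^d$ is \emph{potentially integral} if $Z\cap G(\OO_K)^d$ is Zariski dense in $Z$ for some number field $K\subset\C$. A conjugacy class $C$ is \emph{integral} if its image in $G\git G=T/W$ is a $\Zb$-point, or equivalently if $\Cb$ meets $T(\Zb)$. It is \emph{polarisable} if
\[
\Cb=\bigcup_{y\in G}y\,tU_P\,y^{-1}
\]
for a standard parabolic subgroup $P=LU_P$ and an element $t$ in the centre of its Levi subgroup $L$.
\end{defn}

Quasi-unipotent classes are integral. Regular classes are polarisable with $P=B$, and their closures are the fibres of $G\to G\git G$ \cite{St65}. Richardson unipotent classes are polarisable, and so are all classes in type $\mathsf A$. For conjugation invariant subvarieties $Z_1,\dots,Z_n$ of $G$ we write
\[
R_g(Z_1,\dots,Z_n):=\Bigl\{(a,b,c)\in G^{2g}\times\prod_jZ_j:[a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_n=1\Bigr\},
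\]
where $[a,b]=aba^{-1}b^{-1}$. Our main result is the following

\begin{thm*}
Let $G$ be a split connected reductive group, let $g,n\geq0$, and let $C_1,\dots,C_n$ be integral conjugacy classes of which at least $m$ are regular. Suppose that one of the following holds:
\begin{enumerate}
\item $m\geq1$ and every $C_j$ is polarisable,
\item $2g+m\geq3$,
\item $G$ is almost simple and at least $8\dim G+4$ of the $C_j$ are noncentral,
\item $n=0$.
\end{enumerate}
Then $R_g(\Cb_1,\dots,\Cb_n)$ is potentially integral, and hence so is its open subset $R_g(C_1,\dots,C_n)$.
\end{thm*}

The eigenvalues need not be generic or be roots of unity, and components consisting of reducible representations are included.

\begin{example}
Part (i) applies to three regular unipotent classes in $\mathsf E_8$ with $g=0$. The character variety has expected dimension $3\cdot240-2\cdot248=224$, whilst the pure mapping class group is trivial and so cannot produce new points.
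\end{example}

\begin{example}
The transvections in $\mathrm{Sp}_4$ form a class of dimension $4$. It is not polarisable, since noncentral polarisable classes have dimension $2\dim U_P\geq6$. Parts (ii) and (iii) allow such classes.
\end{example}

\begin{example}
If $\Gamma$ is a cocompact Fuchsian group of genus at least two, then $\mathrm{Hom}(\Gamma,G)$ is a finite union of varieties $R_g(C_1,\dots,C_n)$ for classes of finite order. By (ii), the conjecture holds for smooth projective varieties of any dimension with fundamental group $\Gamma$.
\end{example}

For exact classes in genus zero or one which fall outside (i)--(iii) we prove nothing. For $\mathrm{SL}_r$ and quasi-unipotent classes, \cite{OAI} obtains density in the character variety in those cases as well. They are not needed for the conjecture: a relative character variety of a curve is the image of $R_g(\Cb_1,\dots,\Cb_n)$ with every $C_j$ regular, under a morphism defined over $\Z$. Parts (i) and (iv) therefore give the

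\begin{cor*}
The conjecture of Coccia and Litt holds for every smooth connected complex curve and every split connected reductive group.
\end{cor*}

\section{Crossing the surface relation}

In this section we prove the main Lemma and part (i) of the main Theorem.

Potential integrality passes to finite unions, products, closures, open subsets and images under morphisms defined over $\Zb$; we will use this without comment. Affine spaces and split tori have dense integral points over any $\OO_K$ with infinitely many units, so the big cell shows that $G$ is potentially integral. The substitution $(c_j,c_{j+1})\mapsto(c_jc_{j+1}c_j^{-1},c_j)$ is an automorphism over $\Z$, so we may reorder the punctures.

\subsection{Crossing a positive braid}

\begin{notation}
We write $N_w:=N\cap w^{-1}N_-w$ and $N^w:=N\cap w^{-1}Nw$. Multiplication $N_w\times N^w\to N$ is an isomorphism over $\Z$.
\end{notation}

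The following is the form of the crossing procedure of \cite{HL,Mal} that we need.

\begin{lem}\label{lem:cross}
The following hold over $\Z$.
\begin{enumerate}
\item For a reduced word $w=s_{i_1}\cdots s_{i_l}$, the map
\[
\A^l\times N^w\longrightarrow N\dot w,\qquad(z,u)\longmapsto p_{i_1}(z_1)\cdots p_{i_l}(z_l)\,u
\]
is an isomorphism.
\item There are an automorphism $(q,z)\mapsto(q,z')$ of $B\times\A^1$ and a morphism $q':B\times\A^1\to B$ such that $q\,p_i(z)=p_i(z')\,q'$.
\end{enumerate}
\end{lem}

\begin{proof}
(i): Moving the $\dot s_{i_j}$ to the right turns $p_{i_1}(z_1)\cdots p_{i_l}(z_l)$ into the usual parametrisation of $N_{w^{-1}}\dot w$ by root subgroups. Furthermore $N\dot w=N_{w^{-1}}N^{w^{-1}}\dot w=N_{w^{-1}}\dot wN^w$.

(ii): Write $q=t\,e_i(a)\,u$ with $t\in T$ and $u\in N^{s_i}$. Since $p_i(z)$ normalises $N^{s_i}$, we may take $z'=\alpha_i(t)(a+z)$ and $q'=s_i(t)\,p_i(z)^{-1}u\,p_i(z)$.
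\end{proof}

We deduce the main Lemma:

\begin{proof}
Use part (i) to replace each variable $u_j$ by coordinates on $\A^{\ell(w_j)}\times N^{w_j}$. The product $u_1x_1\cdots u_kx_k$ becomes a word with two kinds of factors: letters $p_i(z)$, each with its own variable $z$, and elements of $B$ depending only on a point of $\mathbf T\times\prod_jN^{w_j}$.

We read this word from left to right, starting from the space $\mathbf T\times\prod_jN^{w_j}$. At each stage we will have finitely many spaces $\mathbf T\times\Gm^a\times\A^b$, mapping over $\mathbf T$ to the space of all variables introduced so far and jointly covering its complex points. On each of them the partial product will have the form $u\dot vq$, where $v\in W$ is constant and $u,q$ are morphisms over $\Z$ to $N$ and $B$.

A factor in $B$ is absorbed into $q$. For a letter $p_i(z)$, part (ii) allows us to take $z'$ as the new variable, and the partial product becomes $u\dot v\,p_i(z')\,q'$. If $v(\alpha_i)$ is positive then $\dot ve_i(z')\dot v^{-1}\in N$, so this has the required form with $vs_i$ in place of $v$ and with $z'\in\A^1$. If $v(\alpha_i)$ is negative we split into $z'=0$ and $z'\in\Gm$. In the first case $v$ is again replaced by $vs_i$. In the second case we use
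\[
\begin{bmatrix}z'&-1\\1&0\end{bmatrix}=\begin{bmatrix}1&0\\1/z'&1\end{bmatrix}\begin{bmatrix}z'&-1\\0&1/z'\end{bmatrix}.
\]
Conjugation by $\dot v$ moves the first factor into $N$ and the second factor lies in $B$, so we obtain the required form with the same $v$.

At the end of the word, the product lies in $N$ if and only if $v=1$ and the $T$-component $\theta$ of $q$ is trivial. We discard the spaces with $v\neq1$. On the others $\theta$ is a morphism to a torus, so it does not depend on the factor $\A^b$.
\end{proof}

As the units of a Laurent polynomial ring over $\Z$ are signed monomials, each $\theta$ has the form
\begin{equation}\label{eq:theta}
\theta(x,\eta)=\theta_1(x_1)\cdots\theta_k(x_k)\,\theta'(\eta)
\end{equation}
for morphisms $\theta_j:\dot w_jT\to T$ over $\Z$ and a homomorphism $\theta'$.

\subsection{Charts for handles and punctures}

\begin{defn}
Let $Z\subseteq G^d$ be a subvariety stable under conjugation and let $\phi:Z\to G$ be equivariant. A \emph{chart} for $(Z,\phi)$ consists of a parameter space $\Pi$ and morphisms $x_j:\Pi\to\dot w_jT$ for $1\leq j\leq k$ and $\pi:N^k\times\Pi\to Z$, such that the image of $\pi$ is stable under conjugation by $N$ and
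\[
\phi\bigl(\pi(u,\sigma)\bigr)\in u_1x_1(\sigma)\cdots u_kx_k(\sigma)\,N.
\]
The chart is \emph{toric} if $\Pi$ is the product of a split torus and an affine space, and the morphisms $x_j$ and $\pi:N^k\times\Pi\to G^d$ are defined over $\Zb$.
\end{defn}

Parts (i), (ii) and (iv) of the next lemma are modelled on Mellit's construction for $\mathrm{GL}_r$ \cite{Mel}.

\begin{lem}\label{lem:charts}
\begin{enumerate}
\item The variety $G^2$ with the commutator map is covered by finitely many toric charts.
\item So is the closure of an integral polarisable class, with its inclusion into $G$.
\item For any class $C$, the set $C^\circ$ is the image of the chart with $k=1$, $\Pi=S_C$ and $\pi(u,\sigma)=u\sigma u^{-1}$.
\item Given charts for $(Z,\phi)$ and $(Z',\phi')$, the product of their images is the image of a chart for $(Z\times Z',\phi\phi')$. Its parameter space is $\Pi\times\Pi'$, its list of morphisms $x_j$ is the concatenation of the two lists, and it is toric if both charts are.
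\end{enumerate}
\end{lem}

\begin{proof}
(i): Fix $v,w\in W$ and put $\Pi:=\dot vT\times\dot wT$. For $(x,y)\in\Pi$ and $k_1,\dots,k_4\in N$, the commutator of $a=k_1xk_2$ and $b=k_3yk_4$ is
\[
k_1\,x\,(k_2k_3)\,y\,(k_4k_2^{-1})\,x^{-1}\,(k_1^{-1}k_4^{-1})\,y^{-1}\,k_3^{-1}.
\]
The substitution $(u_1,u_2,u_3,u_4)=(k_1,k_2k_3,k_4k_2^{-1},k_1^{-1}k_4^{-1})$ is an automorphism of $N^4$, since one can solve successively for $k_1,k_4,k_2,k_3$. This gives a chart with image $BvB\times BwB$.

(ii): Let $P$ and $t$ polarise the class; then $t\in T(\Zb)$. As $P$ normalises $tU_P=U_Pt$, the closure of the class is the union of the $N$-conjugates of $\dot wU_Pt\dot w^{-1}$, where $w$ runs over the shortest representatives of $W/W_L$. For such $w$ we have $N_w\subseteq U_P$, and hence $U_P=N_w(U_P\cap N^w)$. Put $\Pi:=U_P\cap N^w$, write $u_2=u_2'u_2''$ with $u_2'\in N_w$ and $u_2''\in N^w$, and set
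\[
\pi(u_1,u_2,\sigma):=u_1\dot w\,u_2'\sigma t\,\dot w^{-1}u_1^{-1}.
\]
Since $N^wt\dot w^{-1}\subseteq t\dot w^{-1}N$, this element lies in $u_1\dot w\,u_2\,t\dot w^{-1}N$.

(iii): An element $u\dot w_Cq$ with $u\in N$ and $q\in B$ is the conjugate by $u$ of $\dot w_Cqu$. We take $x_1(\sigma)$ to be the unique element of $\dot w_CT$ with $\sigma\in x_1(\sigma)N$.

(iv): Write $\phi\circ\pi=u_1x_1\cdots u_kx_k\,q$, so that $q$ is a morphism to $N$. On the pair $(\pi,q^{-1}\pi'q)$ the map $\phi\phi'$ takes the value $u_1x_1\cdots u_kx_k\,(\phi'\circ\pi')\,q$, so this pair defines a chart. Its image is the product of the images because the image of $\pi'$ is stable under $N$.
\end{proof}

\begin{notation}
Let $Z=G^{2g}\times Z_1\times\dots\times Z_l$ and $\phi(a,b,c)=\prod_i[a_i,b_i]\prod_jc_j$. For $t\in T(\Zb)$ we put
\[
R_B(Z,t):=\{\rho\in Z:\phi(\rho)\,t\in N\}.
\]
\end{notation}

Let $C_t$ denote the regular class whose closure contains $t$. The morphism
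\begin{equation}\label{eq:flag}
G\times R_B(Z,t)\longrightarrow R_g(Z_1,\dots,Z_l,\Cb_t),\qquad(y,\rho)\longmapsto y\bigl(\rho,\phi(\rho)^{-1}\bigr)y^{-1}
\end{equation}
is surjective, so its target is potentially integral whenever $R_B(Z,t)$ is.

\begin{prop}\label{prop:decomp}
Let $C_1,\dots,C_l$ be integral classes and let $J\subseteq\{1,\dots,l\}$. Suppose that $Z_j=C_j$ for $j\in J$, and that $Z_j=\Cb_j$ with $C_j$ polarisable for $j\notin J$. Put $S:=\prod_{j\in J}S_{C_j}$ and let $R^\circ\subseteq R_B(Z,t)$ be the open subset where $c_j\in C_j^\circ$ for all $j\in J$. Then $R^\circ$ is a finite union of sets $F(E)$, where
\[
E=\Bigl\{(\sigma,\eta,z)\in S\times H\times\A^b:\tau_0\prod_{j\in J}\tau_j(\sigma_j)=\lambda(\eta)\Bigr\}
\]
and $F:S\times H\times\A^b\to Z$ is a morphism over $\Qb$, such that:
\begin{enumerate}
\item $\lambda:H\to T$ is a homomorphism of split tori and $\tau_0\in T(\Zb)$;
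\item for $j\in J$, the morphism $\tau_j:C_j^\circ\to T$ is invariant under conjugation by $N$, and the coordinate $c_j$ of $F(\sigma,\eta,z)$ is $N$-conjugate to $\sigma_j$;
\item if $J$ is empty then $F$ is defined over $\Zb$.
\end{enumerate}
\end{prop}

\begin{proof}
If $g=l=0$ there is nothing to prove. Otherwise Lemma \ref{lem:charts} covers the subset of $Z$ where $c_j\in C_j^\circ$ for $j\in J$ by finitely many charts, whose parameter spaces are products of $S$, a split torus and an affine space. On such a chart the defining condition of $R_B(Z,t)$ reads $u_1x_1\cdots u_k(x_kt)\in N$. Apply the main Lemma, let $F$ be the result of substituting $\nu$ into $\pi$, and collect all torus parameters into $H$ and all affine parameters into $\A^b$. By (\ref{eq:theta}), the equation $\theta=1$ has the stated form. Each $\tau_j$ factors through the projection $Bw_{C_j}B\to\dot w_{C_j}T$, which is invariant under left and right multiplication by $N$.
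\end{proof}

Part (i) of the main Theorem follows:

\begin{proof}
We may assume that $C_n=C_t$ is regular. By (\ref{eq:flag}) and the proposition with $J=\varnothing$, it suffices to show that $\lambda^{-1}(\tau_0)$ has dense integral points over some number field. If it is nonempty, Smith normal form gives coordinates on $H$ in which it is defined by equations $\eta_i^{d_i}=\epsilon_i$ for $1\leq i\leq r$, with $d_i\geq1$ and $\epsilon_i\in\Zb^\times$. It is therefore a finite union of translates of a split subtorus by $\Zb$-points.
\end{proof}

\section{Integral points on slices}

In this section we prove the main Proposition, and combine it with Proposition \ref{prop:decomp} into a criterion for potential integrality. Moving integral points along conics is a classical technique \cite{Beu,HT}; here the conics come from the lines in the flag variety.

Morphisms over $K$ are continuous for the congruence topology, and $G(\OO_K)^d$ is open in $G(K)^d$. A regular function on $V\times V'$ is a finite sum of products of regular functions on the factors, so the congruence topology on $(V\times V')(K)$ is the product topology. Hence a product of varieties which spread also spreads. In a linear algebraic group, the congruence subgroups form a basis of neighbourhoods of the identity.

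\subsection{Tori}

We use two classical results. The arithmetic subgroups of a $K$-torus $A$ have rank $\sum_{v\mid\infty}\mathrm{rk}_{K_v}A-\mathrm{rk}_KA$ \cite[Theorem 5.12]{PR}. Every subgroup of finite index in $\OO_K^\times$ contains a congruence subgroup \cite{Che}.

\begin{lem}\label{lem:tori}
Let $K$ be a large number field.
\begin{enumerate}
\item Affine spaces and arbitrary $K$-tori spread.
\item Let $V$ be a smooth variety which spreads, let $\lambda:H\to T'$ be a surjective homomorphism of split tori and let $\tau:V\to T'$ be a morphism. Then every geometrically irreducible component of $V\times_{T'}H$ which is defined over $K$ spreads.
\end{enumerate}
\end{lem}

\begin{proof}
(i): The case of affine space is clear. As $K$ has at least two complex places, a congruence subgroup of a nontrivial torus has positive rank. Now let $\Gamma$ be a congruence subgroup of a torus $A$. If its Zariski closure were a proper subgroup, there would be a nontrivial $K$-subtorus $A'$ meeting this closure in a finite group. But $\Gamma\cap A'$ is infinite, a contradiction.

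(ii): In suitable coordinates the fibre product is the product of a split torus with the finite \'etale cover $V'\to V$ given by equations $\eta_i^{d_i}=\tau_i(v)$ for $1\leq i\leq r$. Regular functions on $V'$ are polynomials in the $\eta_i$ with coefficients regular on $V$, so the topology on $V'(K)$ is induced from $V(K)\times(K^\times)^r$. The $d$-th powers of the elements of a congruence subgroup of $\OO_K^\times$ have finite index in $\OO_K^\times$, so by \cite{Che} the $d$-th power map on $K^\times$ is open. Hence $V'(K)\to V(K)$ is open.

Let $V_0$ be a geometrically irreducible component of $V'$ defined over $K$. As $V'$ is smooth, the characteristic function of $V_0$ is regular, and dividing it by $2$ shows that $V_0(K)$ is open in $V'(K)$. A nonempty open subset of $V_0(K)$ thus has Zariski dense image in $V$. Since $V_0$ is irreducible and finite over $V$, that subset is Zariski dense in $V_0$.
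\end{proof}

\subsection{From lines to slices}

For a simple reflection $s$ with root $\alpha$, let $P_s=B\sqcup BsB$, so that $P_s/B$ is a projective line. The case distinction below is familiar from \cite[Theorem 1.6]{DL}.

\begin{lem}\label{lem:lines}
Let $c\in C^\circ$. There are at most two points $yB\in P_s/B$ such that $y^{-1}cy\notin C^\circ$.
\end{lem}

\begin{proof}
The points with $y^{-1}cy\in C^\circ$ form a nonempty open subset of the line. It therefore suffices to show that a single Bruhat cell contains $y^{-1}cy$ for all but at most two points. Let $v$ be the shortest element of $\langle s\rangle w_C\langle s\rangle$ and let $P_s=LU$ be the Levi decomposition. Then $c\in Ul_1\dot vl_2U$ for some $l_1,l_2\in L$. We may take $y$ in $L$, and then $y^{-1}cy$ lies in the same Bruhat cell as $y^{-1}l_1\dot vl_2y$.

If $v(\alpha)\neq\alpha$ then $\ell(svs)=\ell(v)+2$. The cell is then $BsvsB$ unless $yB=l_1B$ or $yB=l_2^{-1}B$.

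If $v(\alpha)=\alpha$ then $\dot v$ normalises $L$ and $B\cap L$. Putting $l:=l_1\dot vl_2\dot v^{-1}$, we have
\[
y^{-1}l_1\dot vl_2y=\bigl(y^{-1}l\,\dot vy\dot v^{-1}\bigr)\dot v.
\]
This lies in $BvB$ if $yB$ is fixed by the automorphism $yB\mapsto l\,\dot vy\dot v^{-1}B$ of the line, and in $BsvB$ otherwise. An automorphism of $\mathbb P^1$ fixes either every point or at most two.
\end{proof}

We now prove the main Proposition:

\begin{proof}
Write $w:=w_C$. Conjugation $N_{w^{-1}}\times S_C\to C^\circ$ is an isomorphism, with inverse $u\dot wq\mapsto(u,\dot wqu)$. Hence $S_C$ is smooth and geometrically irreducible, and there is a retraction $r:C^\circ\to S_C$. Fix $c\in S_C(K)$ and consider the open subset
\[
\Omega:=\{y\in G:y^{-1}cy\in C^\circ\},
\]
which is stable under right multiplication by $B$. The morphism $\Omega\to S_C$ given by $y\mapsto r(y^{-1}cy)$ is surjective and sends $1$ to $c$. So it suffices to prove that $\Omega$ spreads.

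Let $\mathcal U\subseteq\Omega(K)$ be nonempty and congruence open, with Zariski closure $D$ in $G$. Pick $y\in\mathcal U$ and a simple reflection $s$, and let $G_s$ be the corresponding image of $\mathrm{SL}_2$. By the lemma, the set $\Lambda$ of points $y'B\in P_s/B$ with $yy'\notin\Omega$ has at most two elements. It is Galois stable and does not contain the point $B$.

If $\Lambda$ has two elements, let $A$ be their pointwise stabiliser in $G_s$, which is a $K$-torus. Otherwise $\Lambda$ is contained in a single rational point different from $B$, and we let $A\simeq\mathbb G_a$ be the unipotent radical of its stabiliser in $G_s$. In both cases $yAB\subseteq\Omega$, and $AB$ is dense in $P_s$.

The preimage of $\mathcal U$ under the morphism $A\times B\to\Omega$, $(a,q)\mapsto yaq$ is congruence open and contains the identity. By Lemma \ref{lem:tori}(i) it is Zariski dense, so $yP_s\subseteq D$. As this holds for all $y\in\mathcal U$, we obtain $DP_s\subseteq D$ for every $s$. Similarly $DB\subseteq D$. These subgroups generate $G$, so $D=G$.
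\end{proof}

\subsection{A criterion}

The first integral point is supplied by Rumely's local-global principle.

\begin{thm}[\cite{Rum,MB}]\label{thm:rumely}
Let $X$ be an irreducible separated scheme of finite type over $\OO_K$, which surjects onto $\mathrm{Spec}\,\OO_K$ and has geometrically irreducible generic fibre. Then $X(\Zb)$ is nonempty.
\end{thm}

\begin{cor}\label{cor:rumely}
\begin{enumerate}
\item Let $V\subseteq G^d$ be an irreducible locally closed subvariety over $\Qb$ whose closure meets $G(\Zb)^d$. Then $V\cap G(\Zb)^d$ is Zariski dense in $V$.
\item If $G$ is semisimple, every noncentral integral class contains an element of $G(\Zb)$ which is noncentral modulo every prime.
\end{enumerate}
\end{cor}

\begin{proof}
(i): Let $V'$ be a proper closed subset of $\overline V$ over $\Qb$ containing $\overline V\setminus V$, and choose $K$ over which these varieties and the given point are defined. The closure of $V$ in $G^d_{\OO_K}$ is flat and has a section, so all of its fibres have dimension $\dim V$. The fibres of the closure of $V'$ have smaller dimension, so the theorem applies to its complement.

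(ii): Argue in the same way, also removing the centre, which is finite over $\OO_K$.
\end{proof}

\begin{prop}\label{prop:criterion}
In the setting of Proposition \ref{prop:decomp}, suppose that:
\begin{itemize}
\item[\normalfont(a)] $R_B(Z,t)$ is irreducible and has a point with coordinates in $G(\Zb)$;
\item[\normalfont(b)] $R^\circ$ is nonempty;
\item[\normalfont(c)] whenever $f_j$ are invertible regular functions on $C_j^\circ$ such that $\prod_{j\in J}f_j(c_j)$ is constant on $R^\circ$, each $f_j$ is constant.
\end{itemize}
Then $R_B(Z,t)$ is potentially integral.
\end{prop}

\begin{proof}
By (a) and (b), one of the sets $F(E)$ is dense in $R_B(Z,t)$. Put $T':=\lambda(H)$ and let $\chi$ be a character of $T/T'$. By Proposition \ref{prop:decomp}(ii), the function $\chi(\tau_0)\prod_j\chi(\tau_j(c_j))$ equals $1$ on $F(E)$ and hence on $R^\circ$. By (c) it equals $1$ on all of $\prod_jC_j^\circ$. Thus $\tau_0\prod_j\tau_j$ maps $S$ into $T'$, and
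\[
E=(S\times_{T'}H)\times\A^b.
\]
Choose an irreducible component $E_0$ of $E$ with dense image. This image contains a dense open subset of $R_B(Z,t)$, so by Corollary \ref{cor:rumely}(i) there is a point $e\in E_0(\Qb)$ such that $F(e)$ is integral.

Let $K$ be a large number field over which $e$, $E_0$ and all of the other data are defined. By the main Proposition and Lemma \ref{lem:tori}, the variety $E_0$ spreads. Its $K$-points with integral image form a congruence open set containing $e$. They are therefore dense in $E_0$, and their images are dense in $R_B(Z,t)$.
\end{proof}

\section{Arbitrary conjugacy classes}

In this section we prove parts (ii), (iii) and (iv) of the main Theorem.

For (ii) and (iii) we first reduce to simple groups. There is a central isogeny $\tilde G\to G$ over $\Z$ from the product of a split torus and simply connected almost simple groups. Lift each $C_j$ to a class $\tilde C_j$; it is integral, and it is regular or central exactly when $C_j$ is. Every point of $R_g(\Cb_1,\dots,\Cb_n)$ lifts to a point of the analogous variety for $\tilde G$ with one extra puncture, whose class is one of the finitely many elements of the kernel. That variety is a product over the factors of $\tilde G$, and the torus contributes either a split torus or the empty set. So in the next two subsections we assume that \emph{$G$ is almost simple and simply connected}.

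\subsection{Irreducible fibres}

We verify the hypotheses of the criterion by counting points over finite fields, following the method of Liebeck and Shalev \cite{LS2}. The following character estimates are needed.

\begin{thm}\label{thm:characters}
Let $\chi$ run over the nontrivial irreducible characters of $G(\Fq)$.
\begin{enumerate}
\item \cite[Theorem 1.1]{LS1} If $\mathsf h$ is the Coxeter number and $s>2/\mathsf h$, then $\sum_\chi\chi(1)^{-s}\to0$ as $q\to\infty$.
\item \cite{Glu} There is a constant $\kappa$ such that $|\chi(x)|\leq\kappa q^{-1/2}\chi(1)$ for all $q$, all $\chi$ and all noncentral $x\in G(\Fq)$.
\end{enumerate}
\end{thm}

\begin{defn}
A morphism is \emph{uniform} if it is flat and surjective with geometrically irreducible fibres.
\end{defn}

Uniform morphisms of varieties are universally open, so the base change of one to an irreducible variety is irreducible. Over $\C$, case (ii) of the next lemma goes back to Li \cite{Li}.

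\begin{lem}\label{lem:uniform}
The following morphisms $f:X\to G$ over $\OO_K$ are uniform, and are surjective on $\Zb$-points.
\begin{enumerate}
\item For $G\neq\mathrm{SL}_2$, $m\geq1$, $2g+m\geq3$ and $t_1,\dots,t_{m-1}\in T(\OO_K)$, the map on $N\times G^{2g}\times(G\times N)^{m-1}$ given by
\[
u\prod_{i=1}^g[a_i,b_i]\prod_{j=1}^{m-1}y_jt_ju_jy_j^{-1}.
\]
\item For $g\geq2$, the map $\prod_{i=1}^g[a_i,b_i]$ on $G^{2g}$.
\item For $k>2\dim G$ and elements $\gamma_j\in G(\OO_K)$ which are noncentral modulo every prime, the map $\prod_{j=1}^ky_j\gamma_jy_j^{-1}$ on $G^k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Fq$ be an extension of a residue field of $\OO_K$. Let $V$ be an irreducible unitary representation of $G(\Fq)$ of dimension $d$, and let $e_N$ be the orthogonal projection onto its $N(\Fq)$-invariants. If $e_N\neq0$ then $V$ embeds in a representation induced from a character of $T(\Fq)$, whose $N(\Fq)$-invariants have dimension $|W|$. Hence $|\mathrm{tr}(xe_N)|\leq|W|$ for every $x\in G(\Fq)$.

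By Schur's lemma, the averages of $[a,b]$, of $yt_juy^{-1}$ and of $y\gamma_jy^{-1}$ act on $V$ as the scalars $d^{-2}$, $\mathrm{tr}(t_je_N)/d$ and $\mathrm{tr}(\gamma_j)/d$. For $x\in G(\Fq)$, Fourier inversion gives
\[
\frac{|G(\Fq)|\,|f^{-1}(x)(\Fq)|}{|X(\Fq)|}=\sum_Vd\cdot\mathrm{tr}\Bigl(x^{-1}\cdot\frac1{|X(\Fq)|}\sum_{\xi\in X(\Fq)}f(\xi)\Bigm|V\Bigr).
\]
The trivial representation contributes $1$. In the three cases, the other terms together are bounded in absolute value by
\[
|W|^m\sum_{V\neq1}d^{2-2g-m},\qquad\sum_{V\neq1}d^{2-2g},\qquad|G(\Fq)|\,\kappa^kq^{-k/2},
\]
and these tend to zero by Theorem \ref{thm:characters}.

Put $\delta:=\dim X-\dim G$, using relative dimensions. By the Lang-Weil estimates, the geometric fibre over any closed point of $G_{\OO_K}$ has dimension $\delta$ and exactly one component of that dimension. As $X$ and $G$ are smooth over $\OO_K$, no component has smaller dimension, so this fibre is irreducible. The points of $G_{\OO_K}$ with geometrically irreducible fibre of dimension $\delta$ form a constructible set. It contains all closed points and is therefore everything. A morphism of regular schemes with fibres of the expected dimension is flat, so $f$ is uniform.

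Finally, the fibre over an integral point is flat and surjective over the ring of integers and has geometrically irreducible generic fibre. So Theorem \ref{thm:rumely} applies to it.
\end{proof}

We can now prove part (ii) of the main Theorem for $m\geq1$:

\begin{proof}
In $\mathrm{SL}_2$ every class is polarisable and part (i) applies, so let $G\neq\mathrm{SL}_2$. Order the classes so that $C_j=C_{t_j}$ for $j<m$ and $C_n=C_t$, and put $\overline Z:=G^{2g}\times\prod_{j<n}\Cb_j$. Then $R_B(\overline Z,t)$ is the image of the base change of the morphism in Lemma \ref{lem:uniform}(i) along
\[
\prod_{m\leq j<n}\Cb_j\longrightarrow G,\qquad c\longmapsto(c_m\cdots c_{n-1}t)^{-1}.
\]
Hence it is irreducible and surjects onto $\prod_{m\leq j<n}\Cb_j$, and it has an integral point above each integral point of that product.

Let $J:=\{m,\dots,n-1\}$ and let $Z\subseteq\overline Z$ be the open subset where $c_j\in C_j$ for $j\in J$. Each $C_j$ has an integral point by Corollary \ref{cor:rumely}(i), so $R_B(Z,t)$ satisfies hypothesis (a) of Proposition \ref{prop:criterion}. Hypotheses (b) and (c) hold because $R^\circ$ surjects onto $\prod_{j\in J}C_j^\circ$. Thus $R_B(Z,t)$ is potentially integral. It is dense in $R_B(\overline Z,t)$, and we conclude by (\ref{eq:flag}).
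\end{proof}

For part (iii) we will use the following consequence of Lemma \ref{lem:uniform}(iii) and Corollary \ref{cor:rumely}(ii). Consider an equation requiring a product of independent factors to equal $1$, and select more than $2\dim G$ factors which range over noncentral integral classes. Then
\begin{equation}\label{eq:forget}
\text{the projection which forgets the selected factors is uniform,}
\end{equation}
and it is surjective on integral points. Indeed, the other factors can be moved to one side at the cost of conjugating the selected ones, and uniformity descends along the smooth surjections $G\to C_j$.

\begin{lem}\label{lem:many}
Let $Z=G^{2g}\times C_1\times\dots\times C_l$, where the $C_j$ are integral and at least $2\dim G+3$ of them are noncentral. Then $R_B(Z,t)$ is potentially integral for every $t\in T(\Zb)$.
\end{lem}

\begin{proof}
We apply Proposition \ref{prop:criterion} with $J=\{1,\dots,l\}$, viewing $R_B(Z,t)$ as the solution set of $\phi(\rho)\,t\,u=1$ with $u\in N$. By (\ref{eq:forget}) it is irreducible, has an integral point, and surjects onto $C_i\times C_j$ for any $i\neq j$. This gives (a) and (b).

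For (c), suppose that $f_i$ is nonconstant. The class $C_i$ is smooth, and it has no nonconstant units because $G$ has none. So $f_i$ has a zero or pole along a prime divisor $D\subset C_i$. After inverting all of the $f_j$ if necessary, we may assume that $f_i$ is regular and zero at a general point of $D$. By (\ref{eq:forget}), the preimage of $D$ in $R_B(Z,t)$ is irreducible and surjects onto each $C_j$ with $j\neq i$. Hence at a general point of this preimage we have $c_j\in C_j^\circ$ for all $j\neq i$. There the product $\prod_jf_j(c_j)$ is regular and vanishes, whereas it is a nonzero constant on the dense subset $R^\circ$. This is a contradiction.
\end{proof}

\subsection{Cutting and twisting}

When no puncture is regular, we create regular punctures by cutting the surface along a loop. We then vary the monodromy around that loop by means of Goldman's twist flows \cite{Gol}, which here play the role that Dehn twists play in \cite{CL}.

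\begin{notation}
Fix $t\in T(\Zb)$ such that $1-\alpha(t)$ is a unit for every root $\alpha$. For example, evaluate the sum of the positive coroots at a root of unity whose order is the product of two distinct primes larger than $2\mathsf h$. The class $C_t$ is closed and the centraliser of $t$ is $T$.
\end{notation}

\begin{lem}\label{lem:glue}
Suppose that $t\in T(\OO_K)$, and let $K'$ be the Hilbert class field of $K$.
\begin{enumerate}
\item The map $N\to tN$, $u\mapsto utu^{-1}$ is an isomorphism over $\OO_K$.
\item Every element of $C_t\cap G(\OO_K)$ is conjugate to $t$ under $G(\OO_{K'})$.
\end{enumerate}
\end{lem}

\begin{proof}
(i): On the graded pieces of the filtration of $N$ by height, $u\mapsto t^{-1}utu^{-1}$ acts diagonally by the units $\alpha(t)^{-1}-1$. So one can solve for $u$ by induction on height.

(ii): By Hilbert's Theorem 90 such an element is of the form $a=yty^{-1}$ with $y\in G(K)$. The point $yB$ of the projective scheme $G/B$ extends over $\OO_K$, and its preimage in $G$ is a $B$-torsor. Such a torsor is determined by a tuple of ideal classes, so it becomes trivial over $\OO_{K'}$ by the principal ideal theorem. Thus $yB=y'B$ for some $y'\in G(\OO_{K'})$. Then $y'^{-1}ay'\in tN(\OO_{K'})$ and (i) applies.
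\end{proof}

\begin{lem}\label{lem:twist}
Let $R'\subseteq G^d$ be a potentially integral subvariety. Let $\gamma:G^d\to G$ and $\mathrm{tw}:G^d\times G\to G^d$ be morphisms over $\Z$. Then the set
\[
\{\mathrm{tw}(\rho,\zeta):\rho\in R',\ \gamma(\rho)\text{ is regular semisimple},\ \zeta\in Z_G(\gamma(\rho))\}
\]
is potentially integral.
\end{lem}

\begin{proof}
Choose a large $K$ such that the $\OO_K$-points of $R'$ are dense. The variety of such pairs $(\rho,\zeta)$ is smooth over $R'$, so its projection to $R'$ is open. A nonempty fibre over an $\OO_K$-point is a $K$-torus, in which the elements of $G(\OO_K)$ are dense by Lemma \ref{lem:tori}(i). Hence the integral pairs are dense.
\end{proof}

We complete the proof of part (ii):

\begin{proof}
It remains to treat $m=0$ and $g\geq2$. The variety $R:=R_g(\Cb_1,\dots,\Cb_n)$ is irreducible by Lemma \ref{lem:uniform}(ii). Let $R_t\subseteq R$ be the subvariety where $a_g\in C_t$. Replacing $(a_g,b_g)$ by $(a_g,b_ga_g^{-1}b_g^{-1})$ defines a smooth surjection
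\[
R_t\longrightarrow R_{g-1}(C_t,C_{t^{-1}},\Cb_1,\dots,\Cb_n).
\]
By the case already proven, the target has dense $\OO_K$-points for some large $K$ with $t\in T(\OO_K)$. By Lemma \ref{lem:glue}(ii), at such a point the two new coordinates are $yty^{-1}$ and $y't^{-1}y'^{-1}$ with $y,y'\in G(\OO_{K'})$. The fibre is given by $b_g\in y'Ty^{-1}$, so it has dense $\OO_{K'}$-points. Hence $R_t$ is potentially integral.

Apply Lemma \ref{lem:twist} with $\gamma=b_g$ and the twist $a_g\mapsto a_g\zeta$, which preserves $[a_g,b_g]$. It shows that the subset of $R$ where $(a_g,b_g)$ lies in
\[
\Theta:=\{(a\zeta,b):a\in C_t,\ b\text{ regular semisimple},\ \zeta\in Z_G(b)\}
\]
is potentially integral. The multiplication map $C_t\times T\to G$ is a submersion at $(t,1)$, so $C_tT$ is dense in $G$. Conjugating $b$ into $T$, we see that the constructible set $\Theta$ is dense in $G^2$. The projection $R\to G^2$ to $(a_g,b_g)$ is surjective, because $g\geq2$ and every element of $G(\C)$ is a commutator \cite{Ree}. So the preimage of $\Theta$ contains a nonempty open subset of $R$, which is dense.
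\end{proof}

Part (iii) is proven similarly, using a separating loop:

\begin{proof}
Put $R:=R_g(C_1,\dots,C_n)$ and $\delta:=(2g-1)\dim G+\sum_j\dim C_j$. We first show that $R$ is dense in $R_g(\Cb_1,\dots,\Cb_n)$. Every component of the latter has dimension at least $\delta$. The complement of $R$ is a finite union of varieties $R_g(C_1',\dots,C_n')$ for classes $C_j'\subseteq\Cb_j$, not all equal to $C_j$. If more than $2\dim G$ of the $C_j'$ are noncentral, this variety has dimension less than $\delta$ by (\ref{eq:forget}). Otherwise more than $\dim G$ of the classes have dropped in dimension, and already $G^{2g}\times\prod_jC_j'$ has dimension less than $\delta$.

Now divide the factors of the relation into four consecutive blocks, each containing more than $2\dim G$ noncentral classes, and denote their products by $h_1,\dots,h_4$. By (\ref{eq:forget}), $R$ is irreducible and $(h_1,h_2,h_3):R\to G^3$ is surjective.

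By Lemma \ref{lem:many}, the tuples in the first two blocks with $h_1h_2\in tN$ form a potentially integral set. By Lemma \ref{lem:glue}(i), a morphism over $\Zb$ maps this set onto the set of tuples with $h_1h_2=t$. The same applies to the last two blocks and $t^{-1}$. Taking the product of these two sets and conjugating by $G$, we find that the subvariety $R_t\subseteq R$ where $h_1h_2\in C_t$ is potentially integral.

Apply Lemma \ref{lem:twist} with $\gamma=h_2h_3$ and the twist which conjugates the second and third blocks by $\zeta^{-1}$. It shows that the subset of $R$ where $(h_1,h_2,h_3)$ lies in
\[
\Theta:=\{(h_1,h_2,h_3):h_2h_3\text{ is regular semisimple and }h_1\zeta h_2\zeta^{-1}\in C_t\text{ for some }\zeta\in Z_G(h_2h_3)\}
\]
is potentially integral. As before, it remains to see that $\Theta$ is dense in $G^3$. Conjugating $h_2h_3$ into $T$, it suffices to show that
\[
C_t\times T\times G\longrightarrow G^2,\qquad(a,\zeta,h_2)\longmapsto(a\zeta h_2^{-1}\zeta^{-1},h_2)
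\]
is dominant. If $h_2=\dot w$ lifts a Coxeter element, the first coordinate is $a\,\zeta\,w^{-1}(\zeta)^{-1}\,\dot w^{-1}$, and $\zeta\mapsto\zeta\,w^{-1}(\zeta)^{-1}$ is an isogeny of $T$. So the map is a submersion at $(t,1,\dot w)$.
\end{proof}

\subsection{Closed curves}

We return to an arbitrary split connected reductive group, and finish with part (iv):

\begin{proof}
The case $g=0$ is trivial and the case $g\geq2$ is contained in (ii). For $g=1$ we must consider the variety of commuting pairs $(a,b)$.

Write the Jordan decompositions as $a=a_s\exp X$ and $b=b_s\exp Y$. Then $X$ and $Y$ are commuting elements of the Lie algebra of the reductive group $Z_G(a_s,b_s)^\circ$. By Richardson's theorem \cite{Ric}, $(X,Y)$ is a limit of pairs lying in a common Cartan subalgebra of this Lie algebra. Hence the commuting pairs of semisimple elements are dense.

For such a pair, $b$ acts on $Z_G(a)^\circ$ as a semisimple automorphism, so it normalises a maximal torus of that group \cite[Theorem 7.5]{St68}. This is a maximal torus of $G$ containing $a$. Thus $(a,b)$ is conjugate to a point of $T^w\times\dot wT$ for some $w\in W$, and all points of this set are commuting pairs. Since $T^w$ is a finite union of torsion translates of a split subtorus, the set of conjugates of $T^w\times\dot wT$ is potentially integral. The union of these sets over $w$ is dense, and the claim follows.
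\end{proof}

\small
\begin{thebibliography}{OAI26}
\bibitem[Beu95]{Beu} F. Beukers, \emph{Ternary form equations}, J. Number Theory 54 (1995).
\bibitem[Che51]{Che} C. Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan 3 (1951).
\bibitem[CL25]{CL} S. Coccia and D. Litt, \emph{Density of integral points in the Betti moduli of quasi-projective varieties}, arXiv preprint (2025).
\bibitem[Deo85]{Deo} V. Deodhar, \emph{On some geometric aspects of Bruhat orderings I}, Invent. Math. 79 (1985).
\bibitem[DL76]{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
\bibitem[EG18]{EG} H. Esnault and M. Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018).
\bibitem[Glu95]{Glu} D. Gluck, \emph{Sharper character value estimates for groups of Lie type}, J. Algebra 174 (1995).
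\bibitem[Gol86]{Gol} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).
\bibitem[HL12]{HL} X. He and G. Lusztig, \emph{A generalization of Steinberg's cross section}, J. Amer. Math. Soc. 25 (2012).
\bibitem[HT01]{HT} B. Hassett and Y. Tschinkel, \emph{Density of integral points on algebraic varieties}, in Rational points on algebraic varieties, Progr. Math. 199 (2001).
\bibitem[KP22]{KP} C. Klevdal and S. Patrikis, \emph{$G$-cohomologically rigid local systems are integral}, Trans. Amer. Math. Soc. 375 (2022).
\bibitem[Li93]{Li} J. Li, \emph{The space of surface group representations}, Manuscripta Math. 78 (1993).
\bibitem[LS05a]{LS1} M. Liebeck and A. Shalev, \emph{Character degrees and random walks in finite groups of Lie type}, Proc. London Math. Soc. 90 (2005).
\bibitem[LS05b]{LS2} M. Liebeck and A. Shalev, \emph{Fuchsian groups, finite simple groups and representation varieties}, Invent. Math. 159 (2005).
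\bibitem[Mal21]{Mal} W. Malten, \emph{From braids to transverse slices in reductive groups}, arXiv preprint (2021).
\bibitem[MB89]{MB} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem I}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem[Mel19]{Mel} A. Mellit, \emph{Cell decompositions of character varieties}, arXiv:1905.10685.
\bibitem[OAI26]{OAI} OpenAI, \emph{Integral points on character varieties of curves}, preprint (September 2026), \texttt{github.com/openai/math}.
\bibitem[PR94]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press (1994).
\bibitem[Ree64]{Ree} R. Ree, \emph{Commutators in semi-simple algebraic groups}, Proc. Amer. Math. Soc. 15 (1964).
\bibitem[Ric79]{Ric} R. Richardson, \emph{Commuting varieties of semisimple Lie algebras and algebraic groups}, Compositio Math. 38 (1979).
\bibitem[Rum86]{Rum} R. Rumely, \emph{Arithmetic over the ring of all algebraic integers}, J. Reine Angew. Math. 368 (1986).
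\bibitem[Sev11]{Sev} A. Sevostyanov, \emph{Algebraic group analogues of the Slodowy slices and deformations of Poisson $W$-algebras}, Int. Math. Res. Not. (2011).
\bibitem[Sim92]{Sim} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem[Ste65]{St65} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).
\bibitem[Ste68]{St68} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).
\end{thebibliography}

\end{document}
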